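\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\ov}{\overline}
\newcommand{\mc}{\mathcal}

\title{A direct proof of the Arnold--Givental conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be the fixed locus of an anti-symplectic involution of a closed symplectic manifold, and let $\phi$ be a Hamiltonian diffeomorphism with $\phi(L)\pitchfork L$. Bai, Shelukhin, Wang and Xu recently showed that
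\[
\#(\phi(L)\cap L)\ge \dim H_*(L;\F_2).
\]
We give a short self-contained proof in the same generality, with no Floer complex and no equivariant cohomology. We count real spheres modulo $2$ in one compact moduli space and estimate the rank of the resulting matrix. Bubbling cancels because real algebraic sets are cycles modulo $2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Arnold--Givental conjecture \cite{Gi} predicts that the fixed locus of an anti-symplectic involution meets each transverse Hamiltonian image of itself in at least as many points as the sum of its mod $2$ Betti numbers. Applied to the diagonal, it contains the Arnold conjecture over $\F_2$.

Givental \cite{Gi} treated $\R P^n\subset \C P^n$, and Oh \cite{Oh} treated a class of real forms of Hermitian symmetric spaces. Fukaya--Oh--Ohta--Ono \cite{FOOO} worked under a positivity assumption on spheres, and Frauenfelder \cite{Fr} on certain symplectic quotients. The general case is a theorem of Bai--Shelukhin--Wang--Xu \cite{BSWX}, who also report that a proof has been announced by Hirschi and Porcelli. Rabah \cite{Ra} has since obtained related bounds for unobstructed Lagrangians over finite fields.

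The purpose of this paper is to prove the theorem of \cite{BSWX} by simpler means.

\begin{thma}\label{thm:main}
Let $\tau$ be an anti-symplectic involution of a closed symplectic manifold $(X,\omega)$, and put $L=\mathrm{Fix}(\tau)$. Every Hamiltonian diffeomorphism $\phi$ with $\phi(L)\pitchfork L$ satisfies
\[
\#(\phi(L)\cap L)\ge \dim_{\F_2}H_*(L;\F_2).
\]
\end{thma}

Throughout, $m$ is the left side, $b$ is the right side, and $\dim X=2n$.

\subsection{Overall strategy}
Make $[\omega]$ integral. Consider real spheres which solve Floer's equation on a long finite cylinder and are holomorphic near the poles. Constrain the poles to cycles in $L$, and let $\mathsf M_e$ be the $b\times b$ matrix of mod $2$ counts in area $e$. Switching off the Hamiltonian shows that $\mathsf M_e=0$ for $e<0$ and that $\mathsf M_0$ is the intersection form. So the block matrix $(\mathsf M_{i-j})_{1\le i,j\le d}$ has rank $db$.

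On the other hand, every solution lingers near a symmetric periodic orbit. We add a small damping term which makes it \emph{equal} to that orbit on a short cylinder. The two halves of the solution can then be chosen independently. This writes the block matrix as a sum of $md+O(1)$ matrices of rank at most one. Letting $d\to\infty$ gives $m\ge b$.

It remains to define the counts and to see that they survive the homotopy. After perturbation, the moduli space is locally the real locus of the quotient of a complex variety by a finite group. Such a locus is a mod $2$ cycle. For instance, suppose that a symmetry of a bubble acts on its gluing parameter by $a\mapsto -a$. The real locus of the quotient is the line $\{a^2\in\R\}$, in which the two half-lines $\R/\pm$ and $i\R/\pm$ cancel each other's ends.

\subsection{Comments on technical difficulties}
The proof in \cite{BSWX} constructs Tate Floer cohomology, equivariant PSS and SSP maps, and a homotopy between bimodules. It rests on the coherent global Kuranishi charts, stable smoothings and canonical Whitney stratifications of \cite{BX1,BX3}. None of this is needed here, for three reasons.
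\begin{enumerate}
\item No trajectory breaks. For each $d$ there is one compact moduli space, and it has no corners.
\item The perturbation is given by formulas which are local along the cylinder. Its compatibility with products requires no induction.
\item An explicit rounding of real numbers makes the equations holomorphic up to invariant coefficients. They are then locally equivalent to a fixed algebraic equation.
\end{enumerate}
In return, we obtain only the inequality, and no Floer theory.

Several ingredients come from earlier work. The doubled Hamiltonian is due to G.~Lu (see \cite[\S1.1]{BSWX}), and the reduction to integral $[\omega]$ is used in \cite{BX2}. Estimating intersections through long strips goes back to Floer and Hofer \cite{Fl,Ho}. Cancelling disc bubbles with the involution is the idea of \cite{Oh,FOOO,Fr}; compare \cite{Ge}, and see \cite{Kw} for real loci of spaces of stable maps. Normally polynomial perturbations and their universal zero set are due to Fukaya--Ono \cite{FO2}, and were developed in \cite{Par,BX1}. Thickenings built from local divisors follow \cite{FO1,Pa}. The use of fibrewise smoothness follows \cite{Sw,AMS}, and the deformation to a complex-linear operator is standard. What is new here is the damping and rank argument, the local rounding construction, and the use of the Borel--Haefliger theorem to cancel all bubbling at once.

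We quote Gromov compactness, linear elliptic theory and basic facts about $\ov M_{0,k}$ (all in \cite{MS}), together with textbook complex analysis and topology. The two further inputs are Thom's theorem and the Borel--Haefliger theorem, stated in Sections \ref{sec:proof} and \ref{sec:cycles}.

\subsection{Outline}
Part I defines the moduli space and deduces Theorem \ref{thm:main} from a regularization statement, Theorem \ref{thm:reg}. Part II proves that statement. Section \ref{sec:charts} reduces the equation to finite dimensions, and Section \ref{sec:pert} perturbs it.

\section*{Part I.}

\section{Moduli spaces}

\subsection{Involution symmetric Hamiltonian}
The $(-1)$-eigenspace of $\tau^*$ on $H^2(X;\R)$ is defined over $\mathbb Q$. Hence $\omega$ is a limit of anti-invariant symplectic forms with rational class. If we pass to such a form and keep the Hamiltonian function, then $\phi$ moves slightly in $C^1$ and $m$ is unchanged. After rescaling, we may assume that $[\omega]$ is integral.

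Call a germ of Darboux chart $\psi:(\C^n,0)\to X$ \emph{real} if $\psi(\bar v)=\tau\psi(v)$.

\begin{lemma}\label{lem:chart}
We can compose $\phi$ on both sides with Hamiltonian diffeomorphisms fixing $L$ pointwise so that the following holds. Each point of $L\cap\phi^{-1}(L)$ is the centre of a real chart $\psi$ for which $v\mapsto\phi\psi(iv)$ is also real.
\end{lemma}

\begin{proof}
By transversality, some Darboux chart takes $\R^n$ to $L$ and $i\R^n$ to $\phi^{-1}(L)$. It therefore suffices to make a Darboux chart $\psi$ with $\psi(\R^n)\subset L$ real by a Hamiltonian diffeomorphism which fixes $L$ pointwise and is supported near $\psi(0)$. The equivariant Weinstein theorem gives a real chart $\psi'$ equal to $\psi$ on $\R^n$. Conjugate $\psi^{-1}\psi'$ by $x+iy\mapsto x+iry$ and let $r\to0$. This joins it to the identity through symplectic germs fixing $\R^n$ pointwise. Now cut off the generating Hamiltonian, normalized to vanish on $\R^n$.
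\end{proof}

We use the convention $\omega(\cdot,X_H)=dH$. Choose $H_t$ for $0\le t\le\frac12$, vanishing near the endpoints, with time-$\frac12$ map $\phi$. Extend it to $t\in S^1=\R/\Z$ by $H_{-t}=H_t\circ\tau$. Its flow satisfies $\phi^{-t}=\tau\phi^t\tau$ and $\phi^1=\tau\phi^{-1}\tau\phi$.

By an \emph{orbit} we always mean a $1$-periodic orbit with $\gamma(-t)=\tau\gamma(t)$. The map $\gamma\mapsto\gamma(0)$ identifies orbits with $L\cap\phi^{-1}(L)$, so there are $m$ of them. In the chart of Lemma \ref{lem:chart} we have $\phi^1=-1$. Thus $\psi_t(v)=\phi^t\psi(e^{-i\pi t}v)$ is a loop of charts along $\gamma$, with $\psi_{-t}(\bar v)=\tau\psi_t(v)$.

Choose compatible almost complex structures with $J_{-t}=-\tau_*J_t$ and $J_t=(\psi_t)_*i$ near each $\gamma(t)$. Near the graph of $\gamma$, Floer's operator in the coordinate $v$ is the complex-linear operator
\[
\mathsf L=\partial_s+i\partial_t+\pi .
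\]

\subsection{The damping term}
Write $v=\sum_j e^{r_js}y_j(s)e^{2\pi ijt}$ with $r_j=(2j-1)\pi$. Then $\mathsf L$ acts by $y_j\mapsto y_j'$. Fix a smooth $\beta\ge0$ of integral one, supported in $(-\frac12,\frac12)$. Define an operator $\mathsf N$ by
\[
y_j\mapsto
\begin{cases}
-\beta(s+2)\int\beta(s'+4)\,y_j(s')\,ds' & \text{if } r_j<0,\\
\phantom{-}\beta(s-2)\int\beta(s'-4)\,y_j(s')\,ds' & \text{if } r_j>0 .
\end{cases}
\]
The $j$th mode of its integral kernel carries the factor $e^{-|r_j||s-s'|}$ with $|s-s'|\ge1$, so the kernel is smooth. The operator $\mathsf N$ is complex-linear, commutes with $v\mapsto\ov{v(s,-t)}$, and does not couple $s<0$ to $s>0$.

\begin{lemma}\label{lem:neck}
Let $R\ge5$ and $\vartheta\in[0,1]$, and suppose $\mathsf Lv=\vartheta\,\mathsf Nv$ on $[-R,R]\times S^1$.
\begin{enumerate}
\item If $\vartheta=1$, then $v=0$ for $|s|\le1$.
\item $\|v(s)\|_{L^2}\le e^{-\pi(R-|s|)}\big(\|v(-R)\|_{L^2}+\|v(R)\|_{L^2}\big)$.
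\end{enumerate}
Moreover, $(\mathsf L-\mathsf N)v=f$ is solvable for every smooth $f$ with finitely many modes.
\end{lemma}

\begin{proof}
If $r_j<0$, then $y_j$ passes monotonically from a constant $y$ on $s\le-\frac52$ to the constant $(1-\vartheta)y$ on $s\ge-\frac32$. The case $r_j>0$ is the mirror image. This gives (1) and (2). For the last claim, integrate each mode and choose the constant of integration so that $\mathsf Nv=0$.
\end{proof}

\subsection{Real stable solutions}
A \emph{curve} $C$ is a connected nodal curve of genus zero with distinct smooth marked points $0,1,\infty$. These points and the nodes are \emph{special}. Stabilization gives a map $\pi:C\to\PP$. It is an isomorphism on one \emph{main} component and contracts the others, the \emph{bubbles}. We use the coordinate $e^{2\pi(s+it)}$ on $\PP$.

All maps $u:C\to X$ are continuous, smooth on components, and nonconstant on bubbles with fewer than three special points. Put $\hat u=(\pi,u)$. Spaces of maps carry the Gromov topology. That is, after adding auxiliary marked points, the domains converge as stable curves, the maps converge uniformly and also smoothly away from the nodes, and the energies converge. The conjugate of $(C,u)$ is $(C,u)^\dagger=(\ov C,\tau u)$. We call $(C,u)$ \emph{real} if it is isomorphic to its conjugate. The isomorphism is not part of the data and need not be an involution. A real map has $u(0),u(\infty)\in L$.

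Fix an integer $d\ge1$ and put $C_0=2\max|H|+1$. A \emph{level} of a contractible orbit $\gamma$ is a number in $[-C_0,d+C_0]$ congruent modulo $\Z$ to its action $-\int_{\rm cap}\omega+\int H_t(\gamma)\,dt$. Let $a_1>\dots>a_\ell$ be the levels of all orbits. Then
\begin{equation}\label{eq:levels}
\#\{(k,\gamma): a_k\text{ is a level of }\gamma\}\le m(d+2C_0+1).
\end{equation}
We shall choose a small $\epsilon>0$, and then a large $T$. The \emph{necks} are the cylinders $N_k=\{|s-kT|\le5\}$ for $1\le k\le\ell$. Fix the following smooth data, all symmetric under conjugation.
\begin{itemize}
\item A cutoff $\chi(s)$, compatible structures $J_{s,t}$ parametrized by $\PP$, and an area form on $\PP$. On $0\le s\le(\ell+1)T$ they equal $1$, $J_t$ and $ds\wedge dt$. On the two remaining caps they do not depend on $T$, and $\chi$ decreases to $0$ near the poles.
\item A circle $\T$ of parameters $\lambda$, with disjoint closed arcs $\T_0,\T_1$, and functions $\chi_0:\T\to[0,1]$ and $q_0:\T\to[0,\infty)$. We require $\chi_0=0$ on $\T_0$, $q_0=0$ on $\T_1$, and $\chi_0=1$ wherever $q_0\le4$.
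\item A function $\theta:\R\to[0,1]$ which equals $1$ on $(-\infty,2]$ and is positive exactly on $(-\infty,3)$, and a function $\beta_0\ge0$ which is positive exactly on $(-6,6)$.
\item A metric on $X$, and a function $\mathrm d\ge0$ on $S^1\times X$ which vanishes exactly on the graphs of the orbits and equals $|v|^2$ near them.
\item Cutoffs $\chi_\gamma(|v|)$ equal to $1$ near these graphs, with disjoint supports on which Floer's operator is $\mathsf L$. The interior of $\{\chi_\gamma=1\}$ is the \emph{model region} of $\gamma$.
\end{itemize}
Let $\mathfrak m_u$ be the measure $\pi^*(\text{area})+|du|^2$ on $C$. Define
\begin{align*}
q_k(\lambda,u)&=q_0(\lambda)+\epsilon^{-2}\int_C\beta_0(s-kT)\,\mathrm d(t,u)\,d\mathfrak m_u,\\
\nu_k(u)&=\sum_\gamma\chi_\gamma(u)\,(\psi_t)_*\,\mathsf N\big((\chi_\gamma v)(u)\big),
\end{align*}
where $\mathsf N$ acts on the main component and is centred at $s=kT$. Our equation asks that the bubbles be $J_{s,t}$-holomorphic and that the main component satisfy
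\begin{equation}\label{eq:floer}
\partial_su+J_{s,t}\big(\partial_tu-\chi_0(\lambda)\chi(s)X_H\big)=\sum_k\theta(q_k)\,\nu_k(u).
\end{equation}
We write it as the vanishing of a $(0,1)$-form $\mc F(\lambda,u)$ on $C$. Let $K$ be the space of isomorphism classes of real solutions $(\lambda,u)$ of area $\omega(u)\le d$.

For a given solution, the right side of \eqref{eq:floer} is an ordinary inhomogeneous term of size $O(\epsilon)$ in every $C^j$. Here and below, constants are independent of $T$. Put
\[
\mc A_u(s)=-\int_{\pi^{-1}\{s'\le s\}}u^*\omega+\chi_0(\lambda)\chi(s)\int H_t(u(s,t))\,dt .
\]
Let $E(s,s')$ be $\int|\partial_su|^2$ over $(s,s']\times S^1$ plus the area of the bubbles there. The usual energy identity and Cauchy--Schwarz give
\begin{equation}\label{eq:energy}
\tfrac12E(s,s')\le\mc A_u(s)-\mc A_u(s')+\max|H|\int_s^{s'}|\chi'|+O(\epsilon^2).
\end{equation}
For small $\epsilon$ the energy is therefore bounded, and $-\omega(u)-C_0\le\mc A_u\le C_0$. Since $q_k$ and $\nu_k$ are continuous, Gromov compactness shows that $K$ is compact.

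Compactness also gives the following property for small $\epsilon$, uniformly in $T$.
\begin{enumerate}
\item[(Q)] If $(\lambda,u)\in K$ and $q_k\le3$, then $u$ has no bubbles over $N_k$ and maps $N_k$ into one model region.
\end{enumerate}
Indeed, a limit as $\epsilon\to0$ lies in $\{\mathrm d=0\}$ over $|s-kT|<6$, so it is an orbit without bubbles. If in addition $q_k\le2$, Lemma \ref{lem:neck}(1) shows that $u$ equals an orbit on $|s-kT|\le1$.

\subsection{Every solution stops}

\begin{lemma}\label{lem:stop}
For $\epsilon$ small and $T$ large, the following holds. Let $(\lambda,u)\in K$ with $\lambda\in\T_1$ and $\omega(u)=i-j$, where $1\le i,j\le d$. Then some $k$ satisfies $q_k<\frac12$ and $i+\mc A_u(kT)=a_k$.
\end{lemma}

\begin{proof}
Take a sequence of such solutions with $T\to\infty$ and $i,j$ fixed. For $0\le k\le\ell$, choose $s_k$ in the middle third of $[kT,(k+1)T]$ with $E(s_k-1,s_k+1)\to0$. Along a subsequence, $u(s_k,\cdot)$ converges to an orbit, and $i+\mc A_u(s_k)$ converges to a level $a'_k$. If $\epsilon$ is small compared with the gaps between levels, \eqref{eq:energy} gives $a_0'\ge\dots\ge a'_\ell$.

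Let $k\ge1$ be least with $a'_k\ge a_k$. It exists because $a_\ell$ is the lowest level. By minimality, or because $a_1$ is the highest level, $a'_{k-1}\le a_k$. Hence $a'_{k-1}=a'_k=a_k$, and $E(s_{k-1},s_k)=O(\epsilon^2)$. For small $\epsilon$, compactness forces $u$ to have no bubbles and to stay in one model region on $[s_{k-1},s_k]$. Lemma \ref{lem:neck}(2) now gives $q_k\to0$. Thus $u(kT,\cdot)$ is eventually an orbit. So $i+\mc A_u(kT)$ is a level within $O(\epsilon^2)$ of $a_k$, and it equals $a_k$.
\end{proof}

We fix $\epsilon$ and $T$ from now on.

\section{Proof of the Arnold--Givental conjecture assuming regularization}\label{sec:proof}

By Thom's theorem \cite{Th}, every mod $2$ homology class of $L$ is the image of the fundamental class of a closed smooth manifold. So there is a closed manifold $\Sigma$ with components $\Sigma_1,\dots,\Sigma_b$ of various dimensions, and a smooth map $\Sigma\to L$ representing a basis of $H_*(L;\F_2)$. For $\lambda\in\T_1$ write $q_k=q_k^-+q_k^+$, by splitting the integral at $s=kT$.

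Part II constructs a set $\mc S$ of perturbed solutions, for one $\lambda\in\T_1$. Each element has an underlying real map $u:\PP\to X$ with $\omega(u)\le d$, and points $p_0,p_\infty\in\Sigma$ which constrain the poles. Its \emph{index} is
\[
c_1(u)-n+\dim_{p_0}\Sigma+\dim_{p_\infty}\Sigma .
\]
Let $\mc S_{k,\gamma}$ be the subset where $q_k^\pm<\frac12$ and $u=\gamma$ on $|s-kT|\le1$.

\begin{thm}\label{thm:reg}
The set $\mc S$ can be constructed with the following properties.
\begin{enumerate}
\item No element has negative index, and finitely many have index zero.
\item Let $\mathsf M_e(a,a')\in\F_2$ count the elements of index zero and area $e$ with $p_0\in\Sigma_a$ and $p_\infty\in\Sigma_{a'}$. Then $\mathsf M_e=0$ for $e<0$, and $\mathsf M_0$ is the intersection form of $L$.
\item An element of area $i-j$, where $1\le i,j\le d$, lies in some $\mc S_{k,\gamma}$ with $i+\mc A_u(kT)=a_k$.
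\item An element of $\mc S_{k,\gamma}$ is a pair of halves. The left half determines $p_0$ and $u|_{s\le kT}$, and the right half determines $p_\infty$ and $u|_{s\ge kT}$. The left half of one element and the right half of another form an element of $\mc S_{k,\gamma}$ whenever their total area is at most $d$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By (2) and Poincar\'e duality, the block triangular matrix $\mathsf M=(\mathsf M_{i-j})_{1\le i,j\le d}$ has rank $db$. It counts triples $(i,y,j)$, where $y\in\mc S$ has index zero and area $i-j$. Assign to each triple the pair $(k,\gamma)$ in (3) with $k$ least.

Suppose $(i,y,j)$ and $(i',y',j')$ are assigned the same pair, and exchange their right halves. Since $i+\mc A_u(kT)=i'+\mc A_{u'}(kT)$, the new areas are $i-j'$ and $i'-j$. By (4), both new elements lie in $\mc S$. Their indices add up to zero, so both indices vanish by (1). They are again assigned $(k,\gamma)$, because the minimality of $k$ depends only on $i$ and the left half.

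The triples assigned to $(k,\gamma)$ thus form the product of a set of pairs $(i,\text{left half})$ and a set of pairs $(\text{right half},j)$. They contribute a matrix of rank at most one to $\mathsf M$. By \eqref{eq:levels},
\[
db\le m(d+2C_0+1).
\]
The constant $C_0$ does not depend on $d$, so $b\le m$.
\end{proof}

\section*{Part II.}

\section{Construction of charts}\label{sec:charts}

We describe $K$ by finitely many equations in finitely many variables. Both are grouped into \emph{packets}. Each packet sees only a part of $\PP$ and is used only on a part of $K$.

\subsection{Observables}
A \emph{window} is a component of the complement in $\PP$ of a union of necks. An \emph{observable over} a window $W$ is a function
\[
u\mapsto\int_{C^j}f\big([C;p_1,\dots,p_j],\hat u(p_1),\dots,\hat u(p_j)\big)\,d\mathfrak m_u^{\,j}.
\]
Here $[C;p_1,\dots,p_j]\in\ov M_{0,3+j}$ is the stabilized curve. The function $f$ is smooth, with compact support in the set where its last $j$ arguments are distinct points of $W\times X$. Observables are continuous. If $N_k\subset W$, then $q_k-q_0$ is an observable over $W$.

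\begin{lemma}\label{lem:obs}
If all observables over $W$ agree on two maps $u,u'$ from $K$, then $u$ and $u'$ are isomorphic over $W$.
\end{lemma}

\begin{proof}
Draw independent random points $p_1,p_2,\dots$ from the normalized restriction of $\mathfrak m_u$ to $\pi^{-1}(W)$. Almost surely they are nonspecial, have distinct images, and are dense in the nonconstant components of $\hat u$ over $W$. By hypothesis, the joint law of their images and of the stabilized curves is the same for $u$ and $u'$. So there are two such sequences with $\hat u(p_i)=\hat u'(p_i')$ for all $i$ and $[C;p_1,\dots,p_j]=[C';p_1',\dots,p_j']$ for all $j$. For large $j$, stabilization contracts only the bubbles outside $W$, and the isomorphism no longer depends on $j$. It intertwines $u$ and $u'$ over $W$ by density.
\end{proof}

\subsection{Packets and the thickening}

\begin{defn}
A \emph{packet} $\alpha$ consists of a window $W_\alpha$, a finite set $S_\alpha$, and the following data.
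\begin{enumerate}
\item A conjugation-invariant disjoint union $\Delta_\alpha\subset W_\alpha\times X$ of finitely many closed discs of codimension two. It comes with a $\C$-valued submersion $h_\alpha$, defined near $\Delta_\alpha$ and vanishing on it, which commutes with conjugation.
\item A finite set of smooth $1$-forms on the universal curve $\mc C_\alpha\to\ov M_{0,3+S_\alpha}$, with values in vector fields on $X$ and supported over $W_\alpha$. This set is invariant under conjugation and under $G_\alpha=\mathrm{Sym}(S_\alpha)$. Let $E_\alpha$ be the complex vector space with this set as a basis.
\end{enumerate}
Two packets are \emph{linked} if their windows meet. Let $U_\alpha$ be the following open condition on $(\lambda,u)$. The map $\hat u$ meets $\Delta_\alpha$ at exactly $|S_\alpha|$ points of $C$. These points are nonspecial, and the intersections are transverse, positive and away from $\partial\Delta_\alpha$. Finally, $q_k>1$ for all $N_k\subset W_\alpha$.
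\end{defn}

Let $I$ be a finite set of packets, with weights $w_\alpha$ which are smooth functions of $\lambda$ and finitely many observables. Consider tuples $(\lambda,C,u,\zeta,z,e)$ in which, for each $\alpha\in I$:
\begin{itemize}
\item $U_\alpha$ holds, and $\zeta_\alpha=(\zeta_i)_{i\in S_\alpha}$ is an ordering of $\hat u^{-1}(\Delta_\alpha)$;
\item $z_\alpha=(z_i)_{i\in S_\alpha}$ are distinct nonspecial points of $C$, and $e_\alpha\in E_\alpha$.
\end{itemize}
Points of different packets may coincide. The points $z_\alpha$ give a map $C\to\mc C_\alpha$. Pulling back the forms, evaluating along $u$, and taking $(0,1)$-parts gives a complex-linear map $\eta_\alpha:E_\alpha\to\Omega^{0,1}(u^*TX)$. Let $V_I$ be the space of isomorphism classes of tuples with
\begin{equation}\label{eq:thick}
\mc F(\lambda,u)=\sum_{\alpha\in I}w_\alpha\,\eta_\alpha(e_\alpha).
\end{equation}
Let $D$ be the linearization of \eqref{eq:thick} in $(u,e)$, with $(\lambda,C,z)$ fixed.

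For a real-linear map $A$ between complex vector spaces and $r\in[0,1]$, put $A^r=(1-r)A+rA^\C$, where $A^\C$ is the complex-linear part. Fix an embedding $\jmath:X\to\C^M$ with $\jmath\circ\tau=\bar\jmath$, such that $(d\jmath)^r$ is injective for all $r$ and all $J_{s,t}$. To find one, note that near each point of $\PP\times X$ the injectivity holds for a map $f$ whose differential at that point is complex-linear and invertible. Take finitely many such $f$, together with any embedding, and use the components $f+\ov{f\tau}$ and $i(f-\ov{f\tau})$.

Put $F_\alpha=E_\alpha\oplus(\C^M)^{S_\alpha}$. A subscript $I$ denotes the direct sum, product or disjoint union over $\alpha\in I$. Define the \emph{sampling map}
\[
\sigma:V_I\to F_I,\qquad \sigma_\alpha=\big(e_\alpha,\ (w_\alpha\,\jmath(u(z_i)))_{i\in S_\alpha}\big).
\]
Call a point of $V_I$ \emph{good} if some distinct points among the $z_i$ make $C$ stable, and if, for all $r$, the operator $D^r$ is onto and $(d\sigma)^r$ is injective on $\ker D^r$. At a good point put
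\[
T^r=(d\sigma)^r(\ker D^r)\subset F_I .
\]
The subspace $T^1$ is complex. By Riemann--Roch, its dimension is $n+c_1(u)+\dim E_I$.

Near a good point, the pairs $(C,z)$ form a complex manifold $Z$, which is open in a fibre power of a universal curve. We write its points simply as $z$. Its \emph{strata} are the loci where a given set of nodes persists. A function is \emph{tame} if it is continuous, and smooth over each stratum.

\subsection{Gluing}

\begin{lemma}\label{lem:glue}
Near a good point, $(\lambda,z,\sigma)$ identifies $V_I$ with the graph of a tame map from an open subset of $\T\times Z\times T^0$ to $(T^0)^\perp$. Its derivatives of all orders in the $T^0$-direction are continuous. Nearby points are good. The spaces $T^r$ are jointly continuous in $r$ and the point. They are tame, as are the observables and the jets of $u$ at smooth points.
\end{lemma}

\begin{proof}
Give the curves over $Z$ the metrics induced by a Hermitian metric on their total space $\mc C$. Put $\|\xi\|=\|\xi\|_{L^\infty}+\|\nabla\xi\|_{L^4}$.

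\emph{Step 1: uniform estimates.} We claim that, uniformly in $z$, functions of bounded norm are equicontinuous and
\begin{equation}\label{eq:elliptic}
\|f\|\le C\big(\|\bar\partial f\|_{L^4}+\|f\|_{L^\infty}\big).
\end{equation}
Only the regions $\{xy=\text{const}\}$ near nodes need an argument. There the metric is comparable to $|dx|^2$ on the half $|x|\ge|y|$, and to $|dy|^2$ on the other half. On the latter,
\[
|\nabla_yf|^4\,dA_y=|x/y|^2\,|\nabla_xf|^4\,dA_x\le|\nabla_xf|^4\,dA_x .
\]
So pullback from the $x$-disc is uniformly bounded in $W^{1,4}$, and likewise for $y$. Split $\bar\partial f$ between the two halves, and invert $\bar\partial$ by the Cauchy transforms in $x$ and in $y$. What is left of $f$ is bounded and holomorphic, and we split its Laurent series. On a smaller region this gives $f=f_1(x)+f_2(y)$, where $f_1,f_2$ are bounded in $W^{1,4}$ of a disc by the right side of \eqref{eq:elliptic}. Both claims follow. Freezing coefficients extends \eqref{eq:elliptic} to sections of $u^*TX$, for $u$ of bounded norm.

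\emph{Step 2: linear operators.} Extend the given map smoothly to $\tilde u:\mc C\to X$. Consider the operators $D^r$ along maps whose distance to $\tilde u$ in the norm $\|\cdot\|$ tends to zero, with $(\lambda,z,e,r)$ converging. Let $(\xi,\dot e)$ be a bounded sequence whose images tend to zero in $L^4$. By Step 1, a subsequence converges uniformly, and weakly in $W^{1,4}$, to an element of the limiting kernel. If that element is zero, all lower order and nonlocal terms tend to zero, and \eqref{eq:elliptic} gives $\|\xi\|\to0$.

Let $\mathrm{pr}^r$ be the projection to $T^r$ at the given point. The operator $(D^r,\mathrm{pr}^r(d\sigma)^r)$ is invertible there. By the previous paragraph it is uniformly bounded below nearby. Its index is zero by Riemann--Roch, so it is uniformly invertible. The same convergence shows that the spaces $T^r$ vary continuously.

\emph{Step 3: solutions.} Write $u=\exp_{\tilde u}\xi$. Send $(\xi,e)$ to the difference of the two sides of \eqref{eq:thick}, transported back to $\tilde u$, together with $\mathrm{pr}^0\sigma$. The derivatives of this map of each order are bounded uniformly in $(\lambda,z)$. The error of $\tilde u$ in \eqref{eq:thick} tends to zero in $L^4$, since it is bounded and tends to zero away from the nodes. By Step 2, the inverse function theorem applies on balls of uniform size. This gives the graph, with uniform bounds on its $T^0$-derivatives. Applying the argument at each point of the graph shows that it is continuous. Its $T^0$-derivatives are then continuous by Arzel\`a--Ascoli.

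Conversely, let a sequence of solutions converge in the Gromov topology to the given point. Then $\|\xi\|_{L^\infty}\to0$, and \eqref{eq:thick} and \eqref{eq:elliptic} give
\[
\|\xi\|\le o(1)+C\|\xi\|_{L^\infty}(1+\|\xi\|).
\]
So $\|\xi\|\to0$, and the solutions eventually lie on the graph. Finally, over a stratum the family of curves is smoothly trivial. Smoothness there follows from the usual implicit function theorem and elliptic regularity.
\end{proof}

\subsection{Choosing the packets}
A set $I_0$ of packets is \emph{sufficient} at $(\lambda,u)\in K$ if $U_\beta$ holds for all $\beta\in I_0$ and the following conditions are met.
\begin{enumerate}
\item[(S1)] The $W_\beta$ are the distinct components of the complement of a union of necks, and $u$ has no bubbles over those necks. Every nonconstant component of $\hat u$ which meets $\pi^{-1}(W_\beta)$ carries at least two points of $\zeta_\beta$.
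\item[(S2)] With all weights equal to $1$, the point $z=\zeta$, $e=0$ of $V_{I_0}$ is good.
\item[(S3)] If an automorphism of $C$ permutes each $\zeta_\beta$ and preserves the values of $u$ at these points, then it preserves $u$.
\end{enumerate}

\begin{lemma}
Every point of $K$ has a sufficient set, which remains sufficient nearby.
\end{lemma}

\begin{proof}
Remove the necks with $q_k\le1$ to obtain the windows. By (Q), these necks carry no bubbles, and $D^r=\mathsf L-\mathsf N$ on them for all $r$. The nonconstant components of $\hat u$ are pseudoholomorphic. So the image of a generic point on such a component is not fixed by conjugation, and has finitely many preimages, all nonspecial and immersed. Through any such image point over a window we may add a small disc transverse to all branches, together with its conjugate. We choose $dh_\beta$ complex-linear at the centre. Finitely many discs give (S1), which makes $(C,\zeta)$ stable.

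Suppose $D^r(\xi,0)=0$, and $\xi$ vanishes on the nonconstant components over the windows. Then it vanishes on the removed necks by Lemma \ref{lem:neck}(2). It is constant on each constant bubble, so it vanishes there too. By compactness of $[0,1]$, finitely many more discs make $(d\sigma)^r$ injective on $\ker D^r$ for all $r$. This is independent of the forms, since $(d\sigma)^r$ records $\dot e$.

Only finitely many automorphisms permute the points chosen so far. For each such $\varphi$ with $u\varphi\ne u$, add a disc through a generic point where $u\varphi$ and $u$ differ. This gives (S3), because an automorphism as in (S3) still permutes the earlier points.

Consider a functional which annihilates the image of $D^r$ and all smooth forms supported away from the nodes over the windows. It is supported on the removed necks, so it vanishes by the last claim of Lemma \ref{lem:neck}. Hence finitely many such forms span the cokernels for all $r$. The map $C\to\mc C_\beta$ is an embedding over $W_\beta$. We extend the forms to $\mc C_\beta$ and add their translates, which gives (S2).

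Condition (S1) is open, and (S2) is open by Lemma \ref{lem:glue}. For (S3), let $u_\nu\to u$ have automorphisms $\varphi_\nu$ as in (S3), all inducing the same permutation. Their limit preserves $u$. So $u_\nu$ and $u_\nu\varphi_\nu$ are both close to $u$, with the same $(\lambda,z,\sigma)$. They coincide by Lemma \ref{lem:glue}.
\end{proof}

Let $\alpha$ be a packet chosen in this way at a point of $K$. By Lemma \ref{lem:obs} and compactness of $K\setminus U_\alpha$, there is a function $\mu_\alpha\ge0$ which vanishes at that point and satisfies
\[
K\cap\{\mu_\alpha\le4\}\subset U_\alpha .
\]
We take it to be a conjugation-invariant sum of squares of smooth functions of $\lambda$ and of observables over $W_\alpha$. Cover $K$ by finitely many of the open sets
\[
\{I_0\text{ is sufficient and }\mu_\beta<1\text{ for all }\beta\in I_0\},
\]
and keep only the packets which occur. From now on,
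\[
w_\alpha=\theta(\mu_\alpha+1),\qquad\rho_\alpha=\theta(\mu_\alpha).
\]
Thus $w_\alpha=1$ for $\mu_\alpha\le1$, $w_\alpha=0$ for $\mu_\alpha\ge2$, and $\rho_\alpha>0$ exactly when $\mu_\alpha<3$.

For a set $I$ of packets, let $K_I\subset V_I$ consist of the points with $(\lambda,u)\in K$, $z=\zeta$, $e=0$, and
\begin{equation}\label{eq:type}
\mu_\alpha\le4\ \text{ for }\alpha\in I,\qquad\mu_\alpha\ge3\ \text{ for }\alpha\notin I .
\end{equation}
The set $K_I$ is compact. Its points are good, because at each of them $I$ contains a sufficient set whose weights are locally $1$.

\subsection{The charts}
Let $Y_I$ be the space of pairs consisting of a point of $V_I$ near $K_I$ and a small vector $\mathbf n\in F_I$ orthogonal to $T^0$. Put $x=\sigma+\mathbf n$. For fixed $(\lambda,z)$ this is the normal exponential map of a submanifold of $F_I$. By Lemma \ref{lem:glue}, $(\lambda,z,x)$ are therefore local coordinates on $Y_I$.

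The group $G_I$ acts on $Y_I$ by relabelling, holomorphically in $(z,x)$. Conjugation $\dagger$ commutes with it and is antiholomorphic. A point $y$ is \emph{real} if $y^\dagger\in G_Iy$. Points with smooth domain have trivial stabilizer in $G_I$.

The set $K_I$ is cut out from the real points satisfying \eqref{eq:type} by the equations $\mathbf n=0$, $e=0$, $z=\zeta$. We now give the first and the last of these values in complex vector spaces.

Let $Q^r$ be the orthogonal projection onto $(T^r)^\perp$, and put $Q=Q^1$. Fix a large integer $k_0$, the same for all $I$. Then $\Lambda=Q^1Q^{1-1/k_0}\cdots Q^{1/k_0}$ maps $(T^0)^\perp$ isomorphically onto the complex subspace $\operatorname{im}Q$.

For three distinct marked points, let $\kappa_{abc}:C\to\PP$ be the degree one map sending them to $0,1,\infty$. Write $\kappa_{ab}=\kappa_{ab\infty}$, where $a,b$ stand for $z_a,z_b$. For $i\in S_\alpha$, and $a\ne b$ in $S_\beta$ with $\beta$ linked to $\alpha$, put
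\begin{gather*}
A_{iab}=w_\beta\,\chi_1\big(|\kappa_{ab}(\zeta_i)|\big)\,\ov{\Big(\frac{d\kappa_{ab}}{\partial(h_\alpha\circ\hat u)}(\zeta_i)\Big)},\qquad
B_i=\sum_{a,b}A_{iab}\,\kappa_{ab}(\zeta_i),\\
\mathsf h_i=\sum_{a,b}A_{iab}\,\kappa_{ab}(z_i)-B_i .
\end{gather*}
Here $\chi_1\ge0$ is a compactly supported cutoff, equal to $1$ on a large interval. The holomorphic function $\sum A_{iab}\kappa_{ab}-B_i$ vanishes at $\zeta_i$. The derivative of each summand there is a nonnegative multiple of $\partial(h_\alpha\circ\hat u)$. By (S1) and compactness, at least one multiple is positive. So near $K_I$ the equation $\mathsf h_i=0$ is equivalent to $z_i=\zeta_i$.

Our equations have become the vanishing of the tame equivariant map
\[
\mathbf s=(\Lambda\mathbf n,\ e,\ \mathsf h):Y_I\to\mathbb W_I=F_I\oplus E_I\oplus\C^{S_I}.
\]
It takes values in the image of $\mathbf Q=Q\oplus1\oplus1$, and
\begin{equation}\label{eq:dim}
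\dim_\C(Z\times F_I)-\operatorname{rank}_\C\mathbf Q=n+c_1(u).
\end{equation}

Let $\Pi$ be the orthogonal projection of $F_I$ with kernel $E_I$. Consider
\begin{equation}\label{eq:blocks}
Q-\Pi,\qquad\Lambda\mathbf n-\Pi x,\qquad e-(1-\Pi)x,\qquad(A_{iab}),\qquad(B_i).
\end{equation}
Split each of these into \emph{blocks}, according to the packets to which its indices belong. A block is an array of complex numbers. On it, $G_I$ acts by permutations, and $\dagger$ acts by a permutation and complex conjugation. The blocks have the following two properties.

\smallskip\noindent\textbf{Forgetting.}
Suppose $\mu_\alpha>2$. Then $z_\alpha$ and $e_\alpha$ do not enter \eqref{eq:thick}, and $T^r$ is the sum of $E_\alpha$ and the corresponding space for $I\setminus\alpha$. Hence the blocks not involving $\alpha$ are pulled back from $Y_{I\setminus\alpha}$. Those involving $\alpha$ vanish, except for $A_{iab}$ and $B_i$ with $i\in S_\alpha$ and $a,b\notin S_\alpha$. These do not depend on $(z_\alpha,x_\alpha)$.

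\smallskip\noindent\textbf{Splicing.}
Suppose $q_k\le1$. By the conditions $U_\alpha$, each window of $I$ lies on one side of $N_k$. By (Q), equation \eqref{eq:thick} and every $D^r$ reduce to $\mathsf L-\mathsf N$ on $N_k$. By Lemma \ref{lem:neck}(1), $u$ is an orbit on $|s-kT|\le1$, and the elements of $\ker D^r$ vanish there. The equation on each side involves only the data of that side. So $T^r$, $Q^r$, $\Lambda$ and $\mathbf n$ are direct sums of a left and a right part. Blocks which mix the two sides vanish, and every other block depends only on its own side.

\smallskip
We need one more property. Call $I'\subset I$ \emph{connected} if it is connected under linking. For such a set, let $\kappa_{I'}(z)$ be the list of all cross-ratios $\kappa_{abc}(z_i)$ with $a,b,c\in S_\beta\cup\{0,1,\infty\}$ for some $\beta\in I'$, and $i\in S_{I'}\cup\{0,1,\infty\}$. It takes values in a product $\mathsf P_{I'}$ of projective lines. Let $\iota(z,x)$ consist of $x$ and the $\kappa_{I'}(z)$, for all connected components $I'$ of $I$.

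\begin{lemma}\label{lem:stab}
Near $K_I$, the map $\iota$ is a holomorphic immersion of $Z\times F_I$, and $y$ and $\iota(y)$ have the same stabilizer in $G_I$.
\end{lemma}

\begin{proof}
Take $y\in K_I$ and a sufficient $I_0\subset I$ with weights $1$. Cross-ratios embed $\ov M_{0,k}$ and its universal curve \cite[Appendix D]{MS}. By (S1), each bubble tree and its attaching point are recorded by the stable curve of exactly one $\beta\in I_0$. A further point $z_i$ on that tree belongs to a packet linked to $\beta$, so its position is recorded by $\iota$. A point on the main component is recorded by $\kappa_{01\infty}(z_i)$. Thus $\iota$ is an immersion.

For the same reasons, any $g\in G_I$ fixing $\iota(y)$ is induced by an automorphism of $C$. Since $g$ fixes $x=\sigma$, condition (S3) gives $gy=y$. For $y'$ near $y$, an element fixing $\iota(y')$ fixes $\iota(y)$, and hence $y$. Then $gy'$ and $y'$ have the same local coordinates.
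\end{proof}

\section{Perturbations and real algebraic cycles}\label{sec:pert}

\subsection{Mod $2$ cycles}\label{sec:cycles}
Consider simplicial complexes which are unions of $N$-simplices, and in which every $(N-1)$-simplex is a face of an even number of $N$-simplices. An \emph{$N$-cycle} is a locally compact metrizable space which is locally homeomorphic to open subsets of such complexes.

An $N$-cycle has a fundamental class in Borel--Moore homology over $\F_2$. Indeed, top-degree Borel--Moore homology is a sheaf, and the local classes are determined on the dense set of manifold points. So a proper map from an $N$-cycle to a connected $N$-manifold has a degree in $\F_2$. The degree counts the preimages of any point near which the map is a covering.

\begin{thm}[Borel--Haefliger \cite{BH}; see {\cite[\S11.1]{BCR}}]\label{thm:BH}
Let $R'\subset R$ be real algebraic sets such that $\dim R'<N$ and $R\setminus R'$ is an $N$-manifold. Then the closure of $R\setminus R'$ in the Euclidean topology is an $N$-cycle.
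\end{thm}

\subsection{Rounding}
Fix a smooth even function $\varphi:\R\to[0,1]$ which is $0$ on $[-1,1]$ and $1$ outside $[-2,2]$. For $\delta>0$ and a real array $a=(a_i)$, put
\[
a_i^\flat=\int_0^{a_i}\prod_j\varphi\Big(\frac{\xi-a_j}{\delta}\Big)\,d\xi .
\]
For a complex array, treat the real and imaginary parts separately. This operation is smooth, moves entries by $O(\delta)$, keeps zero entries, and commutes with permutations and with conjugation. Entries which differ by at most $\delta$ become equal.

Apply it separately to each block $f$ of \eqref{eq:blocks}. This preserves the forgetting and splicing properties. Let $\Gamma\subset G_I$ be the stabilizer of a point $y_1$. Near $y_1$, entries of $f$ in the same $\Gamma$-orbit differ by less than $\delta$. Therefore
\begin{equation}\label{eq:flat}
f^\flat(gy)=g f^\flat(y)=f^\flat(y)\qquad\text{for }g\in\Gamma\text{ and }y\text{ near }y_1 .
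\end{equation}

We make one exception. Over $\T_0$, the maps of area zero in $K$ are constant. Near them the stabilizers are trivial, and \eqref{eq:flat} is vacuous. There we interpolate between $f^\flat$ and $f$ with a cutoff in $\lambda$, so that $f^\flat=f$ in area zero over a smaller arc $\T_0'\subset\T_0$.

Define $\mathbf s^\flat$ by substituting the rounded blocks in the formula for $\mathbf s$. The Hermitian matrix $\Pi+(Q-\Pi)^\flat$ is close to $Q$. Let $Q^\flat$ be its spectral projection for the eigenvalues above $\frac12$, and put $\mathbf Q^\flat=Q^\flat\oplus1\oplus1$.

\subsection{The perturbed equation}
For each connected set $I'$ of packets, cover $\mathsf P_{I'}$ by finitely many affine open sets $O$ invariant under $G_{I'}$ and $\dagger$. Choose a subordinate invariant partition of unity $\chi_O$. The $G_{I'}$-equivariant regular maps $O\times F_{I'}\to\mathbb W_{I'}$ form a finitely generated module over the invariant functions. Choose generators $P$ which commute with $\dagger$. Let $\mathsf p_1,\dots,\mathsf p_N$ list all the maps
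\[
\Big(\prod_{\alpha\in I'}\rho_\alpha\Big)\ \chi_O\big(\kappa_{I'}(\zeta)\big)\ P\big(\kappa_{I'}(z),x_{I'}\big).
\]
Each is defined near $K_I$ if $I'\subset I$, and we take it to be zero otherwise. For $c$ in a small open ball $B\subset\R^N$, the perturbed equation is
\begin{equation}\label{eq:pert}
\mathbf Q^\flat\Big(\mathbf s^\flat+\sum_jc_j\,\mathsf p_j\Big)=0 .
\end{equation}

Fix a small compact invariant neighbourhood of $K_I$ in the part of $Y_I$ where \eqref{eq:type} holds. A \emph{solution of type $I$} is a real solution of \eqref{eq:pert} in this neighbourhood, taken modulo $G_I$. As $(\delta,c)\to0$, the left side of \eqref{eq:pert} converges uniformly to $\mathbf s$, so the solutions approach $K_I$. We take $\delta$ and $B$ small enough for each use of this fact below.

Suppose $3\le\mu_\alpha\le4$ for some $\alpha\in I$. Then $\rho_\alpha=0$. By the forgetting property, \eqref{eq:pert} consists of the equation for $I\setminus\alpha$ together with
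\begin{equation}\label{eq:elim}
x_\alpha=0,\qquad\mathsf h_i^\flat=0\quad(i\in S_\alpha).
\end{equation}
Here $\mathsf h_i^\flat$ is a holomorphic function of $z_i$ close to $\mathsf h_i$, so it has a unique simple zero near $\zeta_i$. On this locus, forgetting $\alpha$ is thus a homeomorphism from solutions of type $I$ to solutions of type $I\setminus\alpha$. These identifications along closed sets glue the finitely many types into one metrizable space of pairs $(y,c)$, which is proper over $\T\times B$. Let $\mc Z^\circ$ be its subset with smooth domain, and let $\mc Z$ be the closure of $\mc Z^\circ$.

\subsection{The local model}

\begin{prop}\label{prop:cycle}
The part of $\mc Z$ with a given value of $c_1(u)$ is a cycle of dimension $N+1+n+c_1(u)$. In it, $\mc Z^\circ$ is a smooth manifold, and $\mc Z\setminus\mc Z^\circ$ is covered by countably many manifolds of smaller dimension. On all these manifolds, $(\lambda,c,u(0),u(\infty))$ is smooth.
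\end{prop}

\begin{proof}
Let $(y_1,c^*)$ be a solution, represented with $I=\{\alpha:\mu_\alpha\le3\}$. All nearby solutions have type $I$. Let $\hat\Gamma$ be the stabilizer of $y_1$ in $G_I\times\{1,\dagger\}$, and let $\Gamma=\hat\Gamma\cap G_I$. This subgroup has index two.

\emph{Step 1: holomorphic form.} In \eqref{eq:pert}, evaluate the rounded blocks and the factors $\rho_\alpha,\chi_O$ at a point $y$ near $y_1$. Evaluate the explicit occurrences of $(z,x)$ at an independent point $v$. Then compose with $\mathbf Q^\flat(y_1)$, which maps $\operatorname{im}\mathbf Q^\flat(y)$ isomorphically onto the fixed space $\mathbb W=\operatorname{im}\mathbf Q^\flat(y_1)$. The equation becomes
\[
\Psi(v(y),y,c)=0,\qquad v(y)=(z,x).
\]
By \eqref{eq:flat}, $\Psi(v,y,c)$ is holomorphic and $\Gamma$-equivariant in $v$, and $\Gamma$-invariant in $y$. It is tame, and so are its derivatives in $v$ and $c$.

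Suppose $\mu_\alpha(y_1)=3$. The coefficients do not depend on $(z_\alpha,x_\alpha)$, and for $y=y_1$ the $\alpha$-components of $\Psi=0$ are \eqref{eq:elim}. The holomorphic implicit function theorem, with parameters $(y,c)$, eliminates $(z_\alpha,x_\alpha)$ and preserves the listed properties of $\Psi$. Forgetting $\alpha$ does not change the stabilizer, since \eqref{eq:elim} has a unique solution. So we may assume that $\rho_\alpha(y_1)>0$ for all $\alpha\in I$, and that $\Psi(\cdot,y_1,c)$ is still given by \eqref{eq:pert}. Linearize the action of $\hat\Gamma$, so that $v$ lies in a complex vector space $\mathbb V$ and $v(y_1)=0$.

\emph{Step 2: the perturbations generate.} Let $\mc M$ be the module of $\Gamma$-equivariant holomorphic germs $(\mathbb V,0)\to\mathbb W$ over the ring of invariant germs, and let $\mathfrak a$ be the maximal ideal of that ring. We claim that the germs $\partial\Psi/\partial c_j(\cdot,y_1,c^*)$ span $\mc M/\mathfrak a\mc M$.

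For each component $I'$ of $I$, choose $O$ with $\chi_O>0$ at $y_1$. The corresponding maps $P$ together generate the $G_I$-equivariant regular maps $\prod(O\times F_{I'})\to\mathbb W_I$, because $G_I=\prod G_{I'}$. By Lemma \ref{lem:stab}, $\iota$ embeds $(\mathbb V,0)$ in this product at a point with stabilizer $\Gamma$. Interpolation along the $G_I$-orbit and averaging show that every finite jet of an element of $\mc M$ comes from an equivariant regular map. Germs in $\mc M$ which vanish to high order lie in $\mathfrak a\mc M$. This proves the claim.

\emph{Step 3: reduction to an algebraic equation.} Choose minimal polynomial generators $\mathsf g_1,\dots,\mathsf g_k$ of $\mc M$ which are $\hat\Gamma$-equivariant. Write
\[
\Psi(v,y,c)=\sum_{l=1}^k f_l(v,y,c)\,\mathsf g_l(v),
\]
with $f_l$ holomorphic and invariant in $v$. This is possible on a ball by Cartan's Theorem B. By the open mapping theorem, the solution of least $L^2$-norm on a smaller ball is a bounded linear function of $\Psi(\cdot,y,c)$. So the $f_l$ inherit the regularity and invariance of $\Psi$ in $(y,c)$.

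At a real point $y$, the vectors $\Psi(v(y),y,c)$ and $\mathsf g_l(v(y))$ are fixed by one antilinear element of $\hat\Gamma$. So we may replace $f_l(v(y),y,c)$ by its real part $t_l(y,c)$. At $(y_1,c^*)$, the matrix $(\partial f_l/\partial c_j)$ expresses the germs of Step 2 in the basis $\mathsf g_l$ of $\mc M/\mathfrak a\mc M$. It is real and has rank $k$. By the inverse function theorem with parameter $y$, we may use $t_1,\dots,t_k$ in place of $k$ of the coordinates $c_j$. This change is $\Gamma$-invariant and tame, with tame inverse. It identifies the solution space near $(y_1,c^*)$ with an open subset of
\[
\Big\{([v],t)\in(\mathbb V/\Gamma)(\R)\times\R^k:\ \sum_lt_l\,\mathsf g_l(v)=0\Big\}\times\R^{N-k+1}.
\]
The last factor includes $\lambda$. The affine variety $\mathbb V/\Gamma$ gets its real structure from $\hat\Gamma/\Gamma$.

\emph{Step 4: the algebraic equation gives a cycle.} Let $\mathbb V^{\rm free}$ be the locus where $\Gamma$ acts freely. It contains all points with smooth domain. By interpolation, the vectors $\mathsf g_l(v)$ span $\mathbb W$ at each of its points. So the complex equation $\sum t_l\mathsf g_l(v)=0$ defines a vector bundle over $\mathbb V^{\rm free}/\Gamma$. Its total space is smooth of dimension $k+\dim\mathbb V-\dim\mathbb W$. The complement of this bundle in its Zariski closure has smaller dimension. By Theorem \ref{thm:BH}, the Euclidean closure of its real points is a cycle.

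The nodal curves form a proper analytic subset near $0\in\mathbb V$. So the points with smooth domain are dense among the real points of the bundle, and the cycle is the local model of $\mc Z$. Its dimension is given by \eqref{eq:dim}. The nodal part of the cycle lifts to a semianalytic subset of $\mathbb V\times\R^k$ of smaller dimension. Decompose this subset into analytic manifolds, each lying over one stratum of $Z$. Tameness gives the remaining assertions.
\end{proof}

\subsection{Proof of Theorem \ref{thm:reg}}
Extend $\Sigma\to L$ to a smooth family $f_o$, with $o$ in an open ball $B'$, such that $o\mapsto f_o(p)$ is a submersion for every $p\in\Sigma$. Let $\mc Z'$ consist of the points of $\mc Z$ together with $(p_0,p_\infty,o_0,o_\infty)$ satisfying
\[
u(0)=f_{o_0}(p_0),\qquad u(\infty)=f_{o_\infty}(p_\infty).
\]
Locally $\mc Z'$ is the product of $\mc Z$ and a Euclidean space. It maps properly to the connected manifold $\mc P=\T\times B\times B'\times B'$. By Proposition \ref{prop:cycle}, its part of a given index is a cycle of dimension $\dim\mc P+\text{index}$.

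By Sard's theorem, almost every point of $\mc P$ is a regular value on the part with smooth domain, and has no nodal preimage of index $\le0$. Choose such a point with $\lambda\in\T_1$. Let $\mc S$ be the set of its preimages with smooth domain.

(1) This follows from regularity and properness.

(2) The number $\mathsf M_e(a,a')$ is the degree of an open and closed part of $\mc Z'$ over $\mc P$. We compute it at $\lambda$ in the interior of $\T_0'$ and $c=0$. There \eqref{eq:floer} is the Cauchy--Riemann equation. It has no solutions of negative area, and so neither does \eqref{eq:pert}.

In area zero, \eqref{eq:pert} is $\mathbf s=0$, whose real solutions are the constant maps into $L$. At a constant map, the kernel of the linearized Cauchy--Riemann operator consists of the constants, by the energy identity. Since the index is $2n$, that operator is onto. Hence the equations $\mathbf n=0$, $e=0$, $z=\zeta$ are cut out transversely. If $f_{o_0}\pitchfork f_{o_\infty}$, we therefore have a regular value. The degree is the intersection number of $\Sigma_a$ and $\Sigma_{a'}$.

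(3) For small $\delta$ and $B$, each element of $\mc S$ is close to a point of $K$ over $\T_1$. Take $k$ from Lemma \ref{lem:stop} for that point. The inequality $q_k<\frac12$ persists, so $u$ is an orbit on $|s-kT|\le1$ by the splicing property. The number $i+\mc A_u(kT)$ is close to $a_k$ and congruent to it modulo $\Z$, so it equals $a_k$.

(4) Represent each element of $\mc S_{k,\gamma}$ with type $\{\alpha:\mu_\alpha<3\}$. Its left half consists of $p_0$, the map $u|_{s\le kT}$, and the data $(\zeta_\alpha,z_\alpha,e_\alpha,\mathbf n_\alpha)$ of the packets to the left of $N_k$, up to relabelling. The right half is defined in the same way.

Join the left half of one element to the right half of another, with total area at most $d$. The result is real and has $q_k<1$. As $(\delta,c)\to0$, such joins subconverge to joins of two points of $K$. These limits have $q_k\le1$ and solve \eqref{eq:floer}, so they lie in $K$. For small $\delta$ and $B$, the join therefore lies in our charts, and every packet whose window contains $N_k$ has $\mu_\alpha>4$ on it. Each other $\mu_\alpha$ depends on one half only.

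A connected set of the packets present lies on one side of $N_k$. So each $\mathsf p_j$ depends on one half and takes values in the components of that half. By the splicing property, the rounded blocks and $\mathbf Q^\flat$ split in the same way. Thus \eqref{eq:thick} and \eqref{eq:pert} each consist of one equation for the left half and one for the right half. The join satisfies all of them, so it belongs to $\mc S_{k,\gamma}$.

This proves Theorem \ref{thm:reg}, and with it Theorem \ref{thm:main}. \qed

\begin{thebibliography}{BSWX}

\bibitem[AMS]{AMS} M.~Abouzaid, M.~McLean, I.~Smith, \emph{Complex cobordism, Hamiltonian loops and global Kuranishi charts}, arXiv:2110.14320.

\bibitem[BSWX]{BSWX} S.~Bai, E.~Shelukhin, Y.~Wang, G.~Xu, \emph{A proof of the Arnold--Givental conjecture}, arXiv:2608.27242.

\bibitem[BX1]{BX1} S.~Bai, G.~Xu, \emph{A new transversality condition on orbifolds and integer-valued Gromov--Witten type invariants}, arXiv:2201.02688.

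\bibitem[BX2]{BX2} S.~Bai, G.~Xu, \emph{Arnold conjecture over integers}, preprint, 2022.

\bibitem[BX3]{BX3} S.~Bai, G.~Xu, \emph{Integral Hamiltonian Floer theory: Foundations}, arXiv:2606.15847.

\bibitem[BCR]{BCR} J.~Bochnak, M.~Coste, M.-F.~Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem[BH]{BH} A.~Borel, A.~Haefliger, \emph{La classe d'homologie fondamentale d'un espace analytique}, Bull. Soc. Math. France \textbf{89} (1961).

\bibitem[Fl]{Fl} A.~Floer, \emph{Cuplength estimates on Lagrangian intersections}, Comm. Pure Appl. Math. \textbf{42} (1989).

\bibitem[Fr]{Fr} U.~Frauenfelder, \emph{The Arnold--Givental conjecture and moment Floer homology}, Int. Math. Res. Not. (2004).

\bibitem[FOOO]{FOOO} K.~Fukaya, Y.-G.~Oh, H.~Ohta, K.~Ono, \emph{Lagrangian submanifolds in semi-positive symplectic manifolds}, Chapter 8 of the preprint version of \emph{Lagrangian Intersection Floer Theory}.

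\bibitem[FO1]{FO1} K.~Fukaya, K.~Ono, \emph{Arnold conjecture and Gromov--Witten invariant}, Topology \textbf{38} (1999).

\bibitem[FO2]{FO2} K.~Fukaya, K.~Ono, \emph{Floer homology and Gromov--Witten invariant over integer of general symplectic manifolds---summary}, Adv. Stud. Pure Math. \textbf{31} (2001).

\bibitem[Ge]{Ge} P.~Georgieva, \emph{Open Gromov--Witten disk invariants in the presence of an anti-symplectic involution}, arXiv:1306.5019.

\bibitem[Gi]{Gi} A.~Givental, \emph{Periodic mappings in symplectic topology}, Funct. Anal. Appl. \textbf{23} (1989).

\bibitem[Ho]{Ho} H.~Hofer, \emph{Lusternik--Schnirelman-theory for Lagrangian intersections}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{5} (1988).

\bibitem[Kw]{Kw} S.~Kwon, \emph{Real Gromov--Witten invariants on the moduli space of genus 0 stable maps to a smooth rational projective space}, arXiv:math/0410379.

\bibitem[MS]{MS} D.~McDuff, D.~Salamon, \emph{$J$-holomorphic Curves and Symplectic Topology}, 2nd ed., Amer. Math. Soc., 2012.

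\bibitem[Oh]{Oh} Y.-G.~Oh, \emph{Floer cohomology of Lagrangian intersections and pseudo-holomorphic disks III: Arnold--Givental conjecture}, The Floer Memorial Volume, Birkh\"auser, 1995.

\bibitem[Pa]{Pa} J.~Pardon, \emph{An algebraic approach to virtual fundamental cycles on moduli spaces of pseudo-holomorphic curves}, Geom. Topol. \textbf{20} (2016).

\bibitem[Par]{Par} B.~Parker, \emph{Integral counts of pseudo-holomorphic curves}, preprint, 2013.

\bibitem[Ra]{Ra} M.~Rabah, \emph{A Lagrangian Floer theory over the integers and finite fields}, arXiv:2611.16410.

\bibitem[Sw]{Sw} M.~Swaminathan, \emph{Rel-$C^\infty$ structures on Gromov--Witten moduli spaces}, J. Symplectic Geom. \textbf{19} (2021).

\bibitem[Th]{Th} R.~Thom, \emph{Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables}, Comment. Math. Helv. \textbf{28} (1954).

\end{thebibliography}

\end{document}
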